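\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ex}{\mathrm{exact}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
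\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Existence and stability for the \texorpdfstring{$G_2$}{G2}-Laplacian co-flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $G_2$-Laplacian co-flow is the gradient flow of Hitchin's volume functional on co-closed $G_2$-structures. It is not parabolic, and solutions have been known only in special geometric situations. We show that it is well posed as a two-point problem, in which one function is prescribed at the final time. It follows that every co-closed $G_2$-structure $\varphi$ on a compact $7$-manifold becomes the initial value of a smooth solution once we add $d(f\varphi)$ to its dual $4$-form, for a suitable arbitrarily small function $f$. Near any torsion-free $G_2$-structure, and any nearly $G_2$-structure for which one explicit number is not an eigenvalue of the Laplacian, exactly one such correction gives a solution of the normalized flow that stays nearby for all time. This solution converges, even when the deformation theory is obstructed. The result covers the round $7$-sphere and both nearly $G_2$-structures on every 3-Sasakian $7$-manifold. We also prove Shi-type estimates for the flow.
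\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Geometric flows and existence}
Before asking where a geometric flow goes, one has to know where it can start. The Ricci flow and the Laplacian flow of closed $G_2$-structures can start anywhere, since they become parabolic once the diffeomorphism freedom is fixed. Some natural gradient flows are not of this kind, because part of the equation diffuses backwards in time. The usual response is to alter the equation, at the cost of its variational meaning.

In this article we keep the equation and alter the boundary conditions. We do this for the \emph{$G_2$-Laplacian co-flow}, whose critical points up to scale include the torsion-free and the \emph{nearly} $G_2$-structures (n$G_2$). Its backward part turns out to consist of a single function, and this is enough to give the flow a general existence and convergence theory.

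\subsection{Main results}
Our first result is a short-time existence theorem on an arbitrary compact $7$-manifold. Any co-closed $G_2$-structure can be corrected, using one small function, so that the co-flow has a smooth solution starting there. In particular, the co-flow exists for a $C^\infty$-dense set of initial data.

Our second result concerns long-time behaviour. Near a torsion-free or n$G_2$-structure satisfying a mild spectral condition, there is a \emph{unique} correction for which the normalized flow exists for all time and stays close, and this solution converges to a structure of the same type. Thus the classical n$G_2$-structures that are unstable for the parabolic modification of the co-flow are stable for the co-flow itself, once the backward function is chosen correctly.

Finally, we show that bounds on curvature and torsion control all of their derivatives along the flow, away from both ends of the time interval.

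\subsection{\texorpdfstring{$G_2$}{G2}-Laplacian co-flows}
Throughout, $M$ is a compact connected $7$-manifold without boundary. A $G_2$-structure $\varphi$ on $M$ with Hodge dual $\psi$ is \emph{co-closed} if $d\psi=0$. It is then \emph{torsion-free} if $d\varphi=0$, and \emph{n$G_2$} if $d\varphi=\kappa\psi$ for a constant $\kappa\neq0$. The co-flow, introduced (with the opposite sign) by Karigiannis--McKay--Tsui \cite{KMT}, is
\begin{equation}\label{eq:LCF}
\frac{\partial\psi}{\partial t}=\Delta_\psi\psi,\qquad d\psi=0.
\end{equation}
It is the upward gradient flow of Hitchin's volume functional \cite{Hit,Gri13}. Following Lotay--Stein \cite{LS}, we also consider the normalization
\begin{equation}\label{eq:nLCF}
\frac{\partial\psi}{\partial t}=Q(\psi):=\Delta_\psi\psi-\kappa^2\psi,\qquad d\psi=0,
\end{equation}
which differs from \eqref{eq:LCF} by a rescaling of $\psi$ and a change of time variable. We allow $\kappa=0$.

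Grigorian \cite{Gri13} showed that the symbol of \eqref{eq:LCF} is indefinite, even on closed forms and modulo diffeomorphisms. Solutions have been constructed from symmetric or Calabi--Yau data, see for instance \cite{KMT,BFF,LSS,KL,PS}. To our knowledge there is no existence theorem that applies on a general $7$-manifold. The problem is raised in \cite[\S5.2]{Lot}, and the well-posedness of the flow is still listed as open in \cite{LS,DP}. By contrast, the Laplacian flow of closed $G_2$-structures has short-time existence \cite{BX}, Shi-type estimates \cite{LW17} and stability of torsion-free structures \cite{LW19}.

For this reason Grigorian introduced a \emph{modified} co-flow, which is parabolic modulo diffeomorphisms. It has Shi-type estimates \cite{Chen}, and torsion-free structures are stable for a suitable value of its parameter \cite{BV}. However, Lotay--Stein \cite{LS} found that the n$G_2$-structures coming from 3-Sasakian geometry are unstable for it, even after normalization, and that the round sphere has index in the thousands. They also showed, using \cite{KL}, that the same structures attract all solutions of \eqref{eq:nLCF} in certain $3$-parameter families. This suggests returning to \eqref{eq:nLCF}, if the analysis can be carried out.

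\subsection{Summary}
In \S\ref{sec:prelim} we collect some variational formulae, and in \S\ref{sec:critical} we diagonalize the linearization of \eqref{eq:nLCF} at a torsion-free or n$G_2$-structure. In \S\ref{sec:short} we show that, in a DeTurck gauge, the co-flow is a well-posed two-point problem (Theorem \ref{thm:bvp}). This gives our existence result.

\begin{theorem}\label{thm:exist}
Let $\bar\varphi$ be any smooth co-closed $G_2$-structure on $M$, with dual $\bar\psi$. For every sufficiently small $T>0$ there are a smooth function $f_T$ and a smooth solution $\psi(t)$ of \eqref{eq:LCF} on $M\times[0,T]$ with
\[
\psi(0)=\bar\psi+d(f_T\bar\varphi),\qquad \|f_T\|_{C^k}=O(T^N)\ \text{ as } T\to0,\ \text{ for all } k,N.
\]
In particular, in each cohomology class, the initial values of smooth solutions of \eqref{eq:LCF} are $C^\infty$-dense among the co-closed $G_2$-structures.
\end{theorem}

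\begin{remark}
Every $G_2$-structure is homotopic to a co-closed one \cite{CN}. Hence every compact spin $7$-manifold carries solutions of \eqref{eq:LCF}, in every homotopy class of $G_2$-structures. We do not claim that one can take $f_T=0$.
\end{remark}

In \S\ref{sec:stab} we prove our stability theorem. Given $\bar\varphi$ and $\kappa$, let $\cF_+$ be the space of smooth functions that are $L^2$-orthogonal to all eigenfunctions of the Laplacian with eigenvalue at most $\frac12\kappa^2$. For $\kappa=0$ these are the functions of mean zero.

\begin{theorem}\label{thm:stab}
Let $\bar\varphi$ be co-closed with $d\bar\varphi=\kappa\bar\psi$. If $\kappa\ne0$, assume that
\begin{equation}\label{eq:nonres}
\tfrac12\kappa^2\ \text{ is not an eigenvalue of the Laplacian on functions.}
\end{equation}
There is a $C^{13}$-neighbourhood $\cU$ of $\bar\psi$ such that the following hold for every $\psi_0\in[\bar\psi]\in H^4(M)$ sufficiently $C^\infty$-close to $\bar\psi$.
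\begin{enumerate}
\item[(i)] There is exactly one pair, consisting of $f\in\cF_+$ and a smooth solution $\psi(t)\in\cU$ of \eqref{eq:nLCF} for $t\in[0,\infty)$, such that $\psi(0)=\psi_0+d(f\bar\varphi)$.
\item[(ii)] As $t\to\infty$, $\psi(t)$ converges smoothly to the dual $\psi_\infty$ of a co-closed $G_2$-structure with $d\varphi_\infty=\kappa\psi_\infty$.
\item[(iii)] As $\psi_0\to\bar\psi$ smoothly, $\psi(t)\to\bar\psi$ smoothly and uniformly in $t$.
\end{enumerate}
If $\kappa=0$, or more generally if $-\kappa$ is not an eigenvalue of $d*$ on the exact forms in $\Omega^4_{27}$, then the convergence is exponential and $\psi_\infty$ is the pullback of $\bar\psi$ by a diffeomorphism.
\end{theorem}

\begin{remark}
Taking $\psi_0=\bar\psi$ in (i) shows that the correction cannot be omitted: if $0\neq f\in\cF_+$, no solution starting at $\bar\psi+d(f\bar\varphi)$ stays in $\cU$ for all time. We assume nothing about the integrability of infinitesimal n$G_2$ deformations. We make no claim when \eqref{eq:nonres} fails.
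\end{remark}

In \S\ref{sec:shi} we prove derivative estimates, whose absence is pointed out in \cite[\S4.1]{LS}. Here $\bT$ is the full torsion tensor.

\begin{theorem}\label{thm:shi}
For each $k\geq0$ there is a universal constant $C_k$ such that any smooth solution of \eqref{eq:LCF} on $M\times[0,T]$ with $|\Rm|+|\bT|^2\le K$ satisfies
\[
|\nabla^k\Rm|+|\nabla^{k+1}\bT|\le C_k\Big(K+\frac1t+\frac1{T-t}\Big)^{1+k/2}.
\]
\end{theorem}

Finally, in \S\ref{sec:3Sak} we check \eqref{eq:nonres} for the examples studied in \cite{LS}.

\begin{theorem}\label{thm:3Sak}
Theorem \ref{thm:stab} applies to every n$G_2$-structure inducing a quasi-regular Sasaki--Einstein metric or a squashed 3-Sasakian metric. In particular, it applies to the round $7$-sphere and to both natural n$G_2$-structures on any compact 3-Sasakian $7$-manifold.
\end{theorem}

\begin{remark}
Several of our tools come from elsewhere. Mixed initial and terminal conditions are familiar from Perelman's conjugate heat equation and from mean field games, see e.g.\ \cite{CGM}. The Lyapunov--Perron method was adapted to ill-posed quasilinear equations by Mielke \cite{Mie}, and the use of the {\L}ojasiewicz inequality to prove convergence goes back to \cite{Loj,Sim}. The flow \eqref{eq:nLCF} is not given as a gradient flow near an n$G_2$-structure, and the main geometric step is to show that its slow dynamics are nevertheless asymptotically gradient (Proposition \ref{prop:gradient}).
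\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{\texorpdfstring{$G_2$}{G2}-structures}
We use the conventions of \cite{Bry,LS}, and identify vector fields with $1$-forms. The Hodge Laplacian $\Delta$ is non-negative, and $\curl X=*(dX\wedge\psi)$. On $4$-forms the operator $d*$ is formally self-adjoint, and $(d*)^2=\Delta$ on closed $4$-forms. We have $\Omega^4=\Omega^4_1\oplus\Omega^4_7\oplus\Omega^4_{27}$, with projections $\pi_j$, and we write a $4$-form as
\[
\chi=4\rho_0\psi+\rho_1\wedge\varphi+\pi_{27}\chi,\qquad \rho_0\in\Omega^0,\ \rho_1\in\Omega^1.
\]
We recall that $|\psi|^2=7$, $|Y\wedge\varphi|^2=4|Y|^2$ and $*(Y\wedge\varphi)=-Y\lrcorner\psi$. With the orientation fixed, $\varphi$ and the metric $g$ are pointwise real-analytic functions of $\psi$. If $\psi$ varies with velocity $\chi$, then \cite{Bry}
\begin{equation}\label{eq:J}
\dot\varphi=*J\chi,\qquad \dot{\vol}=7\rho_0\vol,\qquad J:=\tfrac34\pi_1+\pi_7-\pi_{27}=-1+\tfrac74\pi_1+2\pi_7 .
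\end{equation}

\subsection{Torsion and its variation}
If $\varphi$ is co-closed then $d\varphi=\tau_0\psi+*\tau_3$, where $\tau_0=\frac17*(\varphi\wedge d\varphi)$ and $*\tau_3\in\Omega^4_{27}$.

\begin{definition}
For a co-closed $G_2$-structure and $\kappa\in\R$ we set
\[
E=d\varphi-\kappa\psi=(\tau_0-\kappa)\psi+*\tau_3,\qquad \cE=\tfrac12\int_M|E|^2\vol .
\]
\end{definition}

Since $\Delta_\psi\psi=d*d\varphi$, the velocity of \eqref{eq:nLCF} factorizes:
\begin{equation}\label{eq:factor}
Q=(d*+\kappa)E .
\end{equation}
Variations at $\psi$ are denoted by $D_\psi$. The first three formulae below are essentially known, cf.\ \cite{Gri13,LS}, but their signs matter, so we include a proof.

\begin{lemma}\label{lem:formulae}
For a co-closed $G_2$-structure and a $4$-form $\chi$,
\begin{align}
\pi_{1\oplus7}Q&=(\tau_0^2-\kappa^2+\tfrac17|\tau_3|^2)\psi+\tfrac74d\tau_0\wedge\varphi,\label{eq:Q17}\\
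D_\psi\tau_0(\chi)&=\tfrac47d^*\rho_1-\tau_0\rho_0-\tfrac27\langle\chi,*\tau_3\rangle,\label{eq:Dtau}\\
D_\psi\tau_0(Q)&=\Delta\tau_0-\tfrac14\tau_0(\tau_0^2-\kappa^2+\tfrac17|\tau_3|^2)-\tfrac27\langle Q,*\tau_3\rangle,\label{eq:backward}\\
D_\psi\cE(\chi)&=\big\langle -Q+(\tfrac74\pi_1+2\pi_7)(Q-\kappa E),\chi\big\rangle_{L^2}+O(\cE\|\chi\|_{C^0}).\label{eq:DE}
\end{align}
\end{lemma}

\begin{proof}
As $*d\varphi\wedge\varphi=0$, we have $d*d\varphi\wedge\varphi=|d\varphi|^2\vol$, which gives $\pi_1Q$. For a vector field $Y$,
\[
\langle Jd\varphi,\cL_Y\psi\rangle_{L^2}=\int\cL_Y\varphi\wedge d\varphi=\tfrac12\int\cL_Y(\varphi\wedge d\varphi)=0 .
\]
Since $Jd\varphi=-d\varphi+\frac74\tau_0\psi$ and $\langle\psi,\cL_Y\psi\rangle=4\Div Y$, it follows that
\[
\langle d*d\varphi,Y\wedge\varphi\rangle_{L^2}=-\langle d\varphi,\cL_Y\psi\rangle_{L^2}=7\langle d\tau_0,Y\rangle_{L^2}.
\]
This proves \eqref{eq:Q17}. Next, $\varphi\wedge\dot\varphi=4*\rho_1$, so varying $7\tau_0\vol=\varphi\wedge d\varphi$ gives
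\[
7\dot\tau_0+49\tau_0\rho_0=*\big(2\dot\varphi\wedge d\varphi-d(\varphi\wedge\dot\varphi)\big)=42\tau_0\rho_0-2\langle\chi,*\tau_3\rangle+4d^*\rho_1 .
\]
This is \eqref{eq:Dtau}, and \eqref{eq:backward} follows using \eqref{eq:Q17}. Finally, the variation of the metric contributes the error term in \eqref{eq:DE}. The remaining contribution is
\[
\langle E,d*J\chi-\kappa\chi\rangle_{L^2}=\langle Jd*E-\kappa E,\chi\rangle_{L^2},
\]
and we conclude by \eqref{eq:J} and \eqref{eq:factor}.
\end{proof}

Equation \eqref{eq:backward} says that $\tau_0$ satisfies a \emph{backward} heat equation along the flow. We shall see that this is the only backward part.

\section{Analysis on torsion-free and nearly \texorpdfstring{$G_2$}{G2}-manifolds}\label{sec:critical}

In this section $d\psi=0$ and $d\varphi=\kappa\psi$, where $\kappa$ may vanish. Then $\Ric=\frac38\kappa^2g$.

\subsection{Exact 4-forms}
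For a function $f$ and a vector field $Y$, set
\[
Af=d(f\varphi),\qquad BY=\cL_Y\psi=-d*(Y\wedge\varphi).
\]
We need the following standard identities; see \cite[\S3]{LS} and \cite{DS}, and \cite{Bry} for $\kappa=0$:
\begin{gather}
\pi_{1\oplus7}(Af+BY)=(\kappa f-\tfrac47d^*Y)\psi+(df-\tfrac\kappa4Y-\tfrac12\curl Y)\wedge\varphi,\label{eq:AB}\\
\curl df=0,\qquad d^*\curl Y=0,\qquad \curl\curl Y=d^*dY+\kappa\curl Y.\label{eq:curl}
\end{gather}
Let $\fa=\ker B$. It consists of Killing fields, so it lies in the $\frac34\kappa^2$-eigenspace of $\Delta$ and is orthogonal to gradients. Let $\cF$ be the $L^2$-orthogonal complement of $\ker(\Delta-\frac7{16}\kappa^2)$ in $\Omega^0$. Note that $\cF_+\subset\cF$.

The next lemma is a version of the decomposition in \cite[\S\S3.4--3.5]{LS}. We reprove it in order to include $\kappa=0$ and to record its analytic properties.

\begin{lemma}\label{lem:decomp}
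The operator $d*$ preserves the space $\Omega^4_{27,\ex}$ of exact forms in $\Omega^4_{27}$. Every exact $4$-form can be written uniquely as
\begin{equation}\label{eq:decomp}
\chi=Af+BY+\eta,\qquad f\in\cF,\quad Y\in\fa^\perp,\quad \eta\in\Omega^4_{27,\ex}.
\end{equation}
Here $f$ and $Y$ are obtained by applying classical pseudodifferential operators of order $-1$ to $\pi_{1\oplus7}\chi$.
\end{lemma}

\begin{proof}
If $\eta\in\Omega^4_{27,\ex}$, then $d*\eta\wedge\varphi=*\eta\wedge d\varphi=0$, and for all $Y$
\[
\langle d*\eta,Y\wedge\varphi\rangle_{L^2}=\langle\eta,J\cL_Y\psi\rangle_{L^2}=\int\eta\wedge\big(d(Y\lrcorner\varphi)+\kappa Y\lrcorner\psi\big)=0 .
\]
This proves the first claim.

The operator $\cD=*\pi_{1\oplus7}d$ on $\Omega^3_1\oplus\Omega^3_7$ is self-adjoint, and it is elliptic by \eqref{eq:AB}. If $\cD\sigma=0$ then $d\sigma\in\Omega^4_{27,\ex}$, so $\|d\sigma\|_{L^2}^2=\int\sigma\wedge d*d\sigma=0$ by the first claim. Thus $\ker\cD$ consists of closed forms, and so it is orthogonal to $*\pi_{1\oplus7}\chi$ for every exact $\chi$. We can therefore solve $\cD\sigma=*\pi_{1\oplus7}\chi$, and then $\chi-d\sigma\in\Omega^4_{27,\ex}$.

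It remains to see that $\cF\oplus\fa^\perp$ is a complement to $\ker\cD$, where we write $\sigma=f\varphi+Y\lrcorner\psi$. If \eqref{eq:AB} vanishes, then applying $d^*$ to its $1$-form part gives $\Delta f=\frac7{16}\kappa^2f$. Every such $f$ occurs: take $Y=\frac4\kappa df$ if $\kappa\neq0$, and $Y=0$ if $\kappa=0$. The elements of $\ker\cD$ with $f=0$ form $\fa$.
\end{proof}

\subsection{The linearized flow}

\begin{proposition}\label{prop:lin}
In terms of \eqref{eq:decomp},
\[
D_\psi Q(\chi)=A(\Delta-\tfrac12\kappa^2)f-\tfrac\kappa4B(df)-(d*+\kappa)^2\eta .
\]
\end{proposition}

\begin{proof}
Since $E=0$, \eqref{eq:factor} gives $D_\psi Q=(d*+\kappa)D_\psi E$, where $D_\psi E=d*J-\kappa$. Diffeomorphism invariance gives $D_\psi E(BY)=0$, and clearly $D_\psi E(\eta)=-(d*+\kappa)\eta$. From $Af=df\wedge\varphi+\kappa f\psi$ we get
\[
d*Af=\kappa Af-B(df),\qquad D_\psi E(Af)=-\tfrac\kappa4Af-B(df).
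\]
By \eqref{eq:AB}, $\pi_{1\oplus7}B(df)=-\frac47(\Delta f)\psi-\frac\kappa4df\wedge\varphi$. Using \eqref{eq:J}, the identity $D_\psi E(B(df))=0$ therefore reads
\[
d*B(df)=-A\Delta f-\tfrac\kappa2B(df).
\]
Applying $d*+\kappa$ to $D_\psi E(Af)$ now gives the result.
\end{proof}

\begin{remark}
The $\Omega^4_{27,\ex}$ part of this formula is in \cite[\S4.2]{LS}. A remark there states that the linearization is non-positive on all exact forms, modulo diffeomorphisms. This has to be amended, as it is positive on the infinite-dimensional space $A\cF_+$, in agreement with the indefinite symbol found in \cite{Gri13}. The main theorems of \cite{LS} do not depend on that remark.
\end{remark}

We choose a gauge that makes the linearization diagonal. In terms of \eqref{eq:decomp}, put
\begin{equation}\label{eq:V}
V\chi=\tfrac\kappa4df-(1+\Delta)Y\in\fa^\perp .
\end{equation}
Then $L=D_\psi Q+BV$ is given by
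\begin{equation}\label{eq:L}
L\chi=A(\Delta-\tfrac12\kappa^2)f-B(1+\Delta)Y-(d*+\kappa)^2\eta .
\end{equation}

\begin{definition}\label{dfn:P}
Let $\cN$ be the kernel of $d*+\kappa$ on $\Omega^4_{27,\ex}$. It is finite-dimensional, and it is zero if $\kappa=0$. Let $P_0\chi$ be the orthogonal projection of $\eta$ to $\cN$. Let $P_+\chi=Af_+$, where $f_+$ is the orthogonal projection of $f$ to $\cF_+$, and let $P_-=1-P_0-P_+$.
\end{definition}

Under the hypotheses of Theorem \ref{thm:stab}, the spectrum of $L$ is negative on the image of $P_-$ and positive on the image of $P_+$, and $\ker L=\cN$.

\section{Short-time existence}\label{sec:short}

We now fix a co-closed background $\bar\varphi$, and assume that either $\kappa=0$ or $\bar\psi$ is exact. Unless stated otherwise, all linear operators and norms refer to the background. We write $\|\cdot\|_m=\|(1+\Delta)^{m/2}\cdot\|_{L^2}$, and $\cX^m$ for the space of exact $4$-forms of class $H^m$. For an interval $I$ we set
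\begin{gather*}
W^m(I)=L^2(I;\cX^{m+1})\cap H^1(I;\cX^{m-1})\subset C(I;\cX^m),\\
\|\chi\|_{W^m(I)}=\sup_I\|\chi\|_m+\|\chi\|_{L^2H^{m+1}}+\|\partial_t\chi\|_{L^2H^{m-1}} .
\end{gather*}
We fix $s=10$ from now on.

\subsection{Gauge fixing}
Let $V$ be a linear operator from $4$-forms to vector fields. The \emph{gauged flow} for an exact form $\chi$ is
\begin{equation}\label{eq:gauged}
\frac{\partial\chi}{\partial t}=\hat Q(\chi):=Q(\bar\psi+\chi)+\cL_{V\chi}(\bar\psi+\chi).
\end{equation}
If $\chi$ is a smooth solution and $\Phi_t$ is the flow of $-V\chi(t)$ with $\Phi_0=\mathrm{id}$, then $\Phi_t^*(\bar\psi+\chi(t))$ solves \eqref{eq:nLCF} with the same initial value. We write $L=D\hat Q(0)$.

\begin{definition}
A pair $(V,\Pi)$ of classical pseudodifferential operators, of orders $1$ and $0$, is \emph{admissible} if $\Pi$ restricts to a projection on exact $4$-forms and $L+\Delta(1-2\Pi)$ is bounded from $\cX^s$ to $\cX^{s-1}$.
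\end{definition}

If $d\bar\varphi=\kappa\bar\psi$, then \eqref{eq:V} and $\Pi=P_+$ form an admissible pair. This follows from \eqref{eq:L}, because $\Delta$ commutes with $A$ and $B$ to leading order. On a general background we use the DeTurck field of \cite{Gri13}, in the form given in \cite{LS}.

\begin{lemma}\label{lem:admissible}
Let $\Delta^{-1}$ be the Green operator on functions and let $Af=d(f\bar\varphi)$. For any co-closed $\bar\varphi$, the following pair is admissible:
\[
V\chi=7d\rho_0+2\curl\rho_1,\qquad \Pi\chi=A\Delta^{-1}d^*\rho_1 .
\]
\end{lemma}

\begin{proof}
Since $\pi_7d\bar\varphi=0$, the form $Af$ has $\rho_1=df$. Hence $\Pi^2=\Pi$.

Consider first a flat torus with $\kappa=0$. For $\chi$ as in \eqref{eq:decomp}, equations \eqref{eq:AB} and \eqref{eq:curl} give $V\chi=-\Delta Y$ and $d^*\rho_1=\Delta f$. So Proposition \ref{prop:lin} gives
\[
L\chi=A\Delta f-B\Delta Y-\Delta\eta=-\Delta(1-2\Pi)\chi .
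\]
In general, the principal symbols of $L$, $\Delta$ and $\Pi$ at a point depend only on the value of $\bar\varphi$ there. Hence the second order symbol of $L+\Delta(1-2\Pi)$ at $\xi$ vanishes on $\xi\wedge\Lambda^3$. Its composition with the Hodge projection onto exact forms therefore has order $1$.
\end{proof}

For any admissible pair we can write $\hat Q(\chi)=Q(\bar\psi)+L\chi+N(\chi)$, where
\begin{equation}\label{eq:N}
N(\chi)=d\big(\alpha(\chi)\nabla\chi+\beta(\chi)+V\chi\lrcorner\chi\big).
\end{equation}
Here $\alpha$ and $\beta$ are smooth fibrewise maps with $\alpha(\chi)=O(|\chi|)$ and $\beta(\chi)=O(|\chi|^2)$. Since $H^s$ is an algebra, for $\chi,\chi'$ small in $H^s$ we have
\begin{multline}\label{eq:Nest}
\|N(\chi)-N(\chi')\|_{s-1}\le C(\|\chi\|_s+\|\chi'\|_s)\|\chi-\chi'\|_{s+1}\\+C(\|\chi\|_{s+1}+\|\chi'\|_{s+1})\|\chi-\chi'\|_s .
\end{multline}

\subsection{The two-point problem}
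Fix an admissible pair $(V,\Pi)$.

\begin{lemma}\label{lem:linear}
There are $T_0\in(0,1]$ and $C$ such that, for every $I=[t_0,t_1]$ with $0<|I|\le T_0$, the map
\[
\chi\mapsto\big((\partial_t-L)\chi,\ (1-\Pi)\chi(t_0),\ \Pi\chi(t_1)\big)
\]
is an isomorphism from $W^s(I)$ to $L^2(I;\cX^{s-1})\oplus(1-\Pi)\cX^s\oplus\Pi\cX^s$, whose inverse has norm at most $C$.
\end{lemma}

\begin{proof}
By expansion in eigenforms, the initial value problem for $\partial_t+\Delta$ is uniquely solvable in $W^s(I)$, with bounds that are uniform for $|I|\le1$. A bounded operator $\cX^s\to\cX^{s-1}$ has norm $O(|I|^{1/2})$ as a map $W^s(I)\to L^2(I;\cX^{s-1})$. So for short intervals such operators can be added by a Neumann series.

As $\Delta$ has scalar symbol, $\Lambda=\Pi\Delta\Pi+(1-\Pi)\Delta(1-\Pi)$ differs from $\Delta$ by such an operator. Since $\Lambda$ commutes with $\Pi$, the equation $\partial_t\chi+\Lambda(1-2\Pi)\chi=F$ decouples. We solve it forwards from $t_0$ for $(1-\Pi)\chi$, and backwards from $t_1$ for $\Pi\chi$. By admissibility, $L+\Lambda(1-2\Pi)$ is again bounded from $\cX^s$ to $\cX^{s-1}$, and a second Neumann series completes the proof.
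\end{proof}

We next prove higher regularity. It is important that smallness is required only in the fixed space $W^s$.

\begin{lemma}\label{lem:reg}
There is $\epsilon_0>0$ with the following property. Let $m\ge s$ and $I=[t_0,t_1]$ with $|I|\le T_0$. Let $\chi\in W^m(I)$ solve \eqref{eq:gauged}, with $\|\chi\|_{W^s(I)}\le\epsilon_0$. Let $\zeta\in C^1(I)$, and suppose that $\zeta(t_0)(1-\Pi)\chi(t_0)$ and $\zeta(t_1)\Pi\chi(t_1)$ lie in $H^{m+1}$. Then $\zeta\chi\in W^{m+1}(I)$. Its norm is bounded in terms of $m$, $\|\zeta\|_{C^1}$, $\|\chi\|_{W^m(I)}$ and these two $H^{m+1}$-norms, independently of $|I|$.
\end{lemma}

\begin{proof}
Choose $Y_0,\dots,Y_{m-s}$ from a fixed finite set of vector fields spanning $TM$, and let $\phi_r$ be the flow of $Y_0$. For $0<r\le1$ put
\[
S=r^{-1}(\phi_r^*-1)\cL_{Y_1}\cdots\cL_{Y_{m-s}} .
\]
This operator commutes with $d$, and $S\chi\in W^s(I)$. If $K$ is a classical pseudodifferential operator of order $j$, then so is $[\cL_Y,K]$, and
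\[
[\phi_r^*,K]=\int_0^r\phi_v^*[\cL_{Y_0},K]\phi_{r-v}^*\,dv .
\]
Thus $[S,K]$ is bounded from $H^{l+j+m-s}$ to $H^l$ for all $l$, uniformly in $r$.

Applying $\zeta S$ to \eqref{eq:gauged} and using \eqref{eq:N}, we find that $u=\zeta S\chi$ satisfies
\[
(\partial_t-L)u=d\big(\alpha(\chi)\nabla u+Vu\lrcorner\chi\big)+F .
\]
Here $F$ is the sum of $\zeta'S\chi$, $\zeta[S,L]\chi$, $\zeta SQ(\bar\psi)$ and exterior derivatives of products. Each factor in these products is a smooth function of $\chi$, or an operator of order at most $m-s+1$ applied to $\chi$, with a difference quotient counted as a derivative. Factors of the latter kind are bounded by $C\|\chi\|_{m+1}$ in $H^s$ and by $C\|\chi\|_m$ in $L^\infty$. The Moser inequality $\|vv'\|_s\le C(\|v\|_s\|v'\|_{L^\infty}+\|v\|_{L^\infty}\|v'\|_s)$ therefore gives
\[
\|F\|_{s-1}\le C(m,\|\zeta\|_{C^1},\|\chi\|_m)\,(1+\|\chi\|_{m+1}).
\]
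Commuting $S$ with $\Pi$ bounds $(1-\Pi)u(t_0)$ and $\Pi u(t_1)$ in $H^s$ by the stated quantities.

The first term on the right of the equation for $u$ has $L^2H^{s-1}$-norm at most $C\epsilon_0\|u\|_{W^s}$, with $C$ independent of $m$. For small $\epsilon_0$ it is absorbed in the estimate of Lemma \ref{lem:linear}. So $\|u\|_{W^s}$ is bounded uniformly in $r$, and we let $r\to0$.
\end{proof}

\begin{theorem}\label{thm:bvp}
After decreasing $\epsilon_0$ and $T_0$, there is $\epsilon_1>0$ such that the following holds for $0<T\le T_0$. Given $\chi_0\in(1-\Pi)\cX^s$ and $\chi_1\in\Pi\cX^s$ of norm at most $\epsilon_1$, there is a unique solution of \eqref{eq:gauged} with
\[
(1-\Pi)\chi(0)=\chi_0,\qquad \Pi\chi(T)=\chi_1,\qquad \|\chi\|_{W^s([0,T])}\le\epsilon_0 .
\]
Any $\chi'$ with $\|\chi'\|_{W^s([0,T])}\le\epsilon_0$ satisfies
\begin{equation}\label{eq:dependence}
\|\chi-\chi'\|_{W^s}\le C\big(\|\chi_0-(1-\Pi)\chi'(0)\|_s+\|\chi_1-\Pi\chi'(T)\|_s+\|\partial_t\chi'-\hat Q(\chi')\|_{L^2H^{s-1}}\big).
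\end{equation}
If $\chi_0,\chi_1$ are smooth then $\chi$ is smooth on $M\times[0,T]$, and $\|\chi\|_{W^m}$ is bounded in terms of $m$ and $\|\chi_0\|_m+\|\chi_1\|_m$. None of the constants depends on $T$.
\end{theorem}

\begin{proof}
By \eqref{eq:Nest}, $N$ maps the $\epsilon_0$-ball of $W^s$ to $L^2H^{s-1}$ with Lipschitz constant $C\epsilon_0$. Also $\|Q(\bar\psi)\|_{L^2H^{s-1}}=O(T^{1/2})$. Existence, uniqueness and \eqref{eq:dependence} follow from Lemma \ref{lem:linear} and the contraction principle. Lemma \ref{lem:reg} with $\zeta=1$ gives the $W^m$ bounds by induction, and the equation then gives smoothness in $t$.
\end{proof}

\begin{remark}
For the pair in Lemma \ref{lem:admissible}, prescribing $\Pi\chi(T)$ means prescribing the function $d^*\rho_1$ at time $T$. By \eqref{eq:Dtau}, this is to leading order a terminal condition on $\tau_0$, as \eqref{eq:backward} suggests.
\end{remark}

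\begin{proof}[Proof of Theorem \ref{thm:exist}]
Take $\kappa=0$ and the pair in Lemma \ref{lem:admissible}. Equation \eqref{eq:gauged} determines a formal power series solution in $t$ that vanishes at $t=0$, whose coefficients are smooth exact forms. By Borel's lemma there is a smooth path $\chi'(t)$ of exact forms with $\chi'(0)=0$ and $\partial_t\chi'-\hat Q(\chi')=O(t^N)$ in every $C^k$, for all $N$. Note that $\|\chi'\|_{W^s([0,T])}=O(T^{1/2})$.

For small $T$, apply Theorem \ref{thm:bvp} with $\chi_0=0$ and $\chi_1=\Pi\chi'(T)$. The solution is smooth, and $\chi(0)=\Pi\chi(0)=d(f_T\bar\varphi)$ with $f_T=\Delta^{-1}d^*\rho_1(\chi(0))$. By \eqref{eq:dependence}, $\|\chi(0)\|_s=O(T^N)$ for all $N$. Every $\|\chi(0)\|_m$ is bounded independently of $T$, so interpolation gives the same decay in all norms. Pulling back by the flow of $-V\chi$ gives the required solution of \eqref{eq:LCF}.
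\end{proof}

\section{Stability}\label{sec:stab}

In this section $\bar\varphi$ is as in Theorem \ref{thm:stab}. We use the gauge \eqref{eq:V} and the projections of Definition \ref{dfn:P}. We write $|x|$ for the $L^2$-norm on $\cN$.

\subsection{Reduction to finite dimensions}
The map $\hat Q:\cX^{s+1}\to\cX^{s-1}$ is real-analytic near $0$, and $L$ is invertible on $\ker P_0$. The implicit function theorem gives real-analytic maps $h$ and $q$, defined near $0\in\cN$, with
\[
h(x)\in\cX^{s+1}\cap\ker P_0,\qquad \hat Q(x+h(x))=q(x)\in\cN .
\]
Both $h$ and $q$ vanish to second order at $0$. The function
\[
G(x)=\cE(\bar\psi+x+h(x))\ge0
\]
is also real-analytic. The following is the key to convergence when there are obstructed deformations.

\begin{proposition}\label{prop:gradient}
There are $\theta\in(0,\frac12]$ and $C$ such that, as $x\to0$ in $\cN$,
\[
\nabla G=-q+o(|q|),\qquad G^{1-\theta}\le C|q|,\qquad \|V(x+h(x))\|_5\le C|q| .
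\]
\end{proposition}

\begin{proof}
If $\cN=0$ there is nothing to prove, so assume $\kappa\neq0$. We evaluate $Q$, $E$, $\tau_0$, $\tau_3$ and the projections $\pi_j$ at $\psi=\bar\psi+x+h(x)$, which is within $O(|x|)$ of $\bar\psi$ in $H^{s+1}$. Put
\[
u=\tau_0-\kappa,\qquad Z=V(x+h(x)),\qquad \cR=|x|\big(|q|+\|Q\|_4\big)+\|E\|_4^2 .
\]
The definition of $q$ reads
\begin{equation}\label{eq:reduced}
Q+\cL_Z\psi=q .
\end{equation}

\emph{Step 1: the scalar torsion.} Apply $D_\psi\tau_0$ to \eqref{eq:reduced}. We have $D_\psi\tau_0(\cL_Z\psi)=Z(u)$. By \eqref{eq:Dtau}, $D_{\bar\psi}\tau_0$ vanishes on $\cN$, so $\|D_\psi\tau_0(q)\|_3\le C|x||q|$. Hence \eqref{eq:backward} gives
\[
\|(\Delta-\tfrac12\kappa^2)u\|_3\le C\cR+C|x|\|u\|_5 .
\]
By \eqref{eq:nonres}, $\|u\|_5\le C\cR$ for small $x$.

\emph{Step 2: the gauge field.} By Step 1 and \eqref{eq:Q17}, $\|\pi_{1\oplus7}Q\|_4\le C\cR$. Also $\|\pi_{1\oplus7}q\|_4\le C|x||q|$, since $q$ has type $27$ for $\bar\psi$. So \eqref{eq:reduced} gives $\|\pi_{1\oplus7}\cL_Z\psi\|_4\le C\cR$. At $\bar\psi$, Lemma \ref{lem:decomp} bounds the $H^5$-norm of any $Y\in\fa^\perp$ by the $H^4$-norm of $\pi_{1\oplus7}BY$. This estimate persists for $\psi$ near $\bar\psi$, and $Z\in\fa^\perp$. Therefore
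\[
\|Z\|_5+\|Q-q\|_4\le C\cR .
\]

\emph{Step 3: the size of $\cR$.} We have $dE=0$ and $d*E=Q-\kappa E$, so elliptic estimates give $\|E\|_4\le C(\|Q\|_3+G^{1/2})$. As $\|Q\|_3\le C|x|$, Step 2 yields $\cR\le C|x|(|q|+\cR)+CG$. Hence
\[
\cR\le C(|x||q|+G).
\]

\emph{Step 4: the gradient.} Apply \eqref{eq:DE} to $\chi=\xi+Dh(x)\xi$ for $\xi\in\cN$. Since $\pi_{1\oplus7}E=u\psi$ and $Dh(x)=O(|x|)$, Steps 1--3 give
\[
|\nabla G+q|\le C(|x||q|+G).
\]
The {\L}ojasiewicz inequality \cite{Loj} for the analytic function $G$, which has $G(0)=0$, states that $G^{1-\theta}\le C|\nabla G|$ near $0$ for some $\theta\in(0,\frac12]$. In particular $G=o(|\nabla G|)$. The first two claims follow, and then Steps 2 and 3 give the third.
\end{proof}

\subsection{Construction of the solution}
Write $\chi=x+h(x)+w$ with $x\in\cN$ and $P_0w=0$, and put $R=N(\chi)-N(x+h(x))$. Then $\hat Q(\chi)=q(x)+Lw+R$, so \eqref{eq:gauged} becomes
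\begin{equation}\label{eq:system}
\begin{aligned}
\dot x&=F_0(x,w):=q(x)+P_0R,\\
\dot w-Lw&=F_1(x,w):=(1-P_0)R-Dh(x)F_0(x,w).
\end{aligned}
\end{equation}
Given $\psi_0$, we impose
\begin{equation}\label{eq:data}
x(0)=x_0:=P_0(\psi_0-\bar\psi),\qquad P_-w(0)=w_0:=P_-\big(\psi_0-\bar\psi-h(x_0)\big).
\end{equation}
These conditions say precisely that $\bar\psi+\chi(0)-\psi_0$ lies in the image of $P_+$. We set $\omega=|x_0|+\|w_0\|_s$, and may assume $\omega>0$.

Let $I_n=[n,n+1]$, and choose $\delta>0$ so that all non-zero eigenvalues of $L$ have modulus greater than $2\delta$. By \eqref{eq:L}, $L$ is a direct sum of three self-adjoint elliptic operators, so we may expand in its eigenforms. Suppose that $P_0F=0$ and that $\|F\|_{L^2(I_k;H^{s-1})}$ is bounded in $k$. Integrating the negative modes from $0$ and the positive modes from $\infty$, we see that $\dot w-Lw=F$ has exactly one bounded solution in $\ker P_0$ with $P_-w(0)=w_0$. It satisfies
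\begin{equation}\label{eq:green}
\|w\|_{W^s(I_n)}\le Ce^{-2\delta n}\|w_0\|_s+C\sum_{k\ge0}e^{-2\delta|n-k|}\|F\|_{L^2(I_k;H^{s-1})} .
\end{equation}

For $\epsilon>0$, let $\tilde x$ be the point nearest to $x$ in the closed $\epsilon$-ball of $\cN$. The \emph{truncated system} is \eqref{eq:system} with $F_i(x,w)$ replaced by $F_i(\tilde x,w)$. Let $\mathcal S$ be the set of pairs $(x,w)$ on $[0,\infty)$ such that $x$ is continuous, $e^{-\delta t}x$ is bounded, $P_0w=0$ and $\|w\|_{W^s(I_n)}\le\epsilon$ for all $n$. In what follows the constants $C$ do not depend on $\epsilon$.

\begin{lemma}\label{lem:fixed}
For small $\epsilon$ and $\omega\le\epsilon^2$, the truncated system has a unique solution in $\mathcal S$ satisfying \eqref{eq:data}. If $r_n=|q(\tilde x(n))|+\omega e^{-\delta n}$, then
\begin{gather}
\|w\|_{W^s(I_n)}+\sup_{I_n}|q(\tilde x)|+\sup_{I_n}|x-x(n)|\le Cr_n,\label{eq:slave}\\
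|x(n+1)-x(n)-q(\tilde x(n))|\le C\epsilon r_n .\label{eq:step}
\end{gather}
\end{lemma}

\begin{proof}
The set $\mathcal S$ is complete for the distance
\[
\sup_ne^{-\delta n}\Big(\sup_{I_n}|x-x'|+\|w-w'\|_{W^s(I_n)}\Big).
\]
By \eqref{eq:Nest}, on each $I_n$ the terms $F_i(\tilde x,w)$ have $L^2H^{s-1}$-norm at most $C\epsilon^2$ and Lipschitz constant at most $C\epsilon$. Insert a pair from $\mathcal S$ into them, integrate the first equation from $x_0$, and solve the second as in \eqref{eq:green}. For small $\epsilon$ this defines a contraction of $\mathcal S$, whose fixed points are exactly the solutions in question.

Put $a_n=\|w\|_{W^s(I_n)}$ and $b_n=\sup_{I_n}|q(\tilde x)|$. By \eqref{eq:Nest}, $\|R\|_{L^2(I_n;H^{s-1})}\le C\epsilon a_n$. Also $h$ and $q$ have Lipschitz constant $C\epsilon$ on the $\epsilon$-ball. Hence
\begin{equation}\label{eq:ab}
a_n\le C\omega e^{-2\delta n}+C\epsilon\sum_ke^{-2\delta|n-k|}(a_k+b_k),\qquad \operatorname*{osc}_{I_n}q(\tilde x)\le C\epsilon(a_n+b_n).
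\end{equation}
Fix $n$ and let $c=\sup_ke^{-\delta|n-k|}(a_k+b_k)$, which is finite. Summing geometric series in \eqref{eq:ab} gives, for every $k$,
\[
a_k\le C\omega e^{-2\delta k}+C\epsilon e^{\delta|n-k|}c,\qquad b_k\le|q(\tilde x(n))|+C\epsilon e^{\delta|n-k|}c .
\]
So $c\le Cr_n+C\epsilon c$, and therefore $a_n+b_n\le c\le Cr_n$. The remaining estimates follow by integrating the equation for $x$ over $I_n$ and using the second bound in \eqref{eq:ab}.
\end{proof}

We now show that the truncation never takes effect.

\begin{lemma}\label{lem:sum}
Let $p=(1-\frac32\theta)/(1-\theta)\in[\frac12,1)$. If $\epsilon$ is small, and $\omega$ is small in terms of $\epsilon$, then $|x(t)|\le\epsilon$ for all $t$ and $\sum_nr_n^p\le C\omega^\theta$.
\end{lemma}

\begin{proof}
Suppose that $|x(n)|\le\epsilon/2$ for $n\le n_0$. Since $r_n\le C\epsilon^2$, \eqref{eq:slave} shows that $|x|\le\epsilon$ on $[0,n_0+1]$. By Proposition \ref{prop:gradient}, $\nabla G=O(|x|^2)$, so the Hessian of $G$ vanishes at $0$. Taylor's formula, \eqref{eq:step} and Proposition \ref{prop:gradient} then give, for $n\le n_0$,
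\[
G(x(n+1))\le G(x(n))-|q(x(n))|^2+o(1)\,r_n^2,
\]
where $o(1)\to0$ as $\epsilon\to0$. Set
\[
\Gamma_n=G(x(n))+(1-e^{-2\delta})^{-1}\omega^2e^{-2\delta n}.
\]
For small $\epsilon$ we have $\Gamma_n-\Gamma_{n+1}\ge\frac14r_n^2$. Proposition \ref{prop:gradient} and $\theta\le\frac12$ give $\Gamma_n^{1-\theta}\le Cr_n$. By concavity,
\[
\Gamma_n^{\theta/2}-\Gamma_{n+1}^{\theta/2}\ge\tfrac\theta8\,\Gamma_n^{\theta/2-1}r_n^2\ge C^{-1}r_n^p .
\]
As $\Gamma_0\le C\omega^2$, we obtain $\sum_{n\le n_0}r_n^p\le C\omega^\theta$. Since $r_n\le r_n^p$, \eqref{eq:slave} now gives $|x(n_0+1)|\le\omega+C\omega^\theta$. This is at most $\epsilon/2$ if $\omega$ is small, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}: existence and convergence]
By Lemmas \ref{lem:fixed} and \ref{lem:sum}, $\chi=x+h(x)+w$ solves \eqref{eq:gauged} on $[0,\infty)$, and $\|\chi\|_{W^s(I_n)}\le C\omega^\theta$. Moreover $x(t)$ converges to some $x_\infty$ with $q(x_\infty)=0$, and $w(t)\to0$ in $H^s$. By Proposition \ref{prop:gradient}, $G(x_\infty)=0$. So $\chi(t)$ converges in $H^s$ to a form $\chi_\infty$ with $E(\bar\psi+\chi_\infty)=0$.

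The form $(1-P_+)\chi(0)=(1-P_+)(\psi_0-\bar\psi)$ is smooth. Apply Lemma \ref{lem:reg} inductively on overlapping intervals of length $T_0$, with cut-offs $\zeta$ that vanish at all endpoints other than $t=0$. This shows that $\chi$ is smooth, and that $\sup_t\|\chi(t)\|_m$ is bounded in terms of $\|\psi_0-\bar\psi\|_m$ for each $m$. In particular $\bar\psi+\chi(0)=\psi_0+d(f\bar\varphi)$ with $f\in\cF_+$, and $\chi(t)\to\chi_\infty$ smoothly.

It remains to undo the gauge. By Proposition \ref{prop:gradient} and \eqref{eq:slave}, $\|V\chi\|_5\le Cr_n$ on $I_n$. Given $k$, interpolating with a sufficiently high norm gives $\|V\chi\|_{C^k}\le C_kr_n^p$ on $I_n$. Here $C_k$ depends on a bound for finitely many derivatives of $\psi_0$. Hence
\[
\int_0^\infty\|V\chi\|_{C^k}\,dt\le C_k\omega^\theta .
\]
The flow $\Phi_t$ of $-V\chi$ therefore converges smoothly to a diffeomorphism $\Phi_\infty$. So $\psi(t)=\Phi_t^*(\bar\psi+\chi(t))$ solves \eqref{eq:nLCF} and converges smoothly to $\Phi_\infty^*(\bar\psi+\chi_\infty)$, which is (ii).

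As $\psi_0\to\bar\psi$ smoothly, the same estimates show that $\Phi_t\to\mathrm{id}$ and $\chi(t)\to0$ in every $C^k$, uniformly in $t$. This is (iii), and it shows that $\psi(t)$ stays in any given neighbourhood $\cU$. If $\cN=0$ then $\chi_\infty=0$ and $r_n=\omega e^{-\delta n}$, which gives the last sentence of the theorem.
\end{proof}

\subsection{Uniqueness}
To prove uniqueness we must put an arbitrary nearby solution into our gauge for all time. The only difficulty is that the gauge transformation may drift along the automorphism group of $\bar\psi$.

\begin{lemma}\label{lem:gauge}
Let $\psi(t)\in[\bar\psi]$, $t\ge0$, be a smooth solution of \eqref{eq:nLCF} with $\|\psi(t)-\bar\psi\|_{C^{s+3}}\le\epsilon'$. If $\epsilon'$ is small, there are diffeomorphisms $\Theta_t$ of class $H^{s+1}$, with $\Theta_0=\mathrm{id}$, such that $\chi=\Theta_t^*\psi(t)-\bar\psi$ solves \eqref{eq:gauged} and $\|\chi\|_{W^s(I_n)}\le C\epsilon'$ for all $n$. Moreover, $\Theta_t^{-1}$ is the flow of $-V\chi$.
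\end{lemma}

\begin{proof}
We need to solve $\partial_t\Theta=d\Theta\big(V(\Theta^*\psi-\bar\psi)\big)$. On $I_n$ we look for $\Theta=a_n\circ\exp Y$. Here $a_n$ lies in the identity component of the automorphism group of $\bar\psi$, and $\exp Y$ is the map $z\mapsto\exp_zY(z)$. The map $\exp Y$ must satisfy the same equation with $\psi$ replaced by $a_n^*\psi$, which is equally close to $\bar\psi$.

By \eqref{eq:V}, $VBY=-(1+\Delta)Y^\perp$, where $Y^\perp$ is the projection of $Y$ to $\fa^\perp$. So the equation takes the form
\[
\partial_tY=-(1+\Delta)Y^\perp+F(Y,t).
\]
Give vector fields the analogue of the $W^{s+1}(I_n)$ norm. The estimates that gave \eqref{eq:Nest} show that, as a map into $L^2(I_n;H^s)$, $F$ has size $C\epsilon'$ at $Y=0$ and Lipschitz constant $C(\epsilon'+\rho)$ on the ball of small radius $\rho$.

Suppose that $Y(n)\in\fa^\perp$ and $\|Y(n)\|_{s+1}\le K\epsilon'$, for some $K\geq1$. If $K\epsilon'$ is small, the contraction principle gives a solution on $I_n$ of norm at most $CK\epsilon'$, and
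\begin{equation}\label{eq:Yn}
\|Y(n+1)\|_{s+1}\le e^{-1}K\epsilon'+C\epsilon'+C(K\epsilon')^2 .
\end{equation}
The map $(a,Y')\mapsto a\circ\exp Y'$, for automorphisms $a$ and $Y'\in\fa^\perp$ of class $H^{s+1}$, is smooth. Its derivative at $(\mathrm{id},0)$ is the identity of $\fa\oplus\fa^\perp$. By the inverse function theorem, $\exp Y(n+1)=a\circ\exp Y'$ with $Y'=Y(n+1)^\perp+O(\|Y(n+1)\|_{s+1}^2)$. So $Y'$ also satisfies \eqref{eq:Yn}, with a larger $C$.

Choose $K=4C$, and then $\epsilon'$ small. Then $\|Y'\|_{s+1}\le K\epsilon'$, and we can continue on $I_{n+1}$ with $a_{n+1}=a_na$ and initial value $Y'$. Starting from $a_0=\mathrm{id}$ and $Y(0)=0$, we obtain $\Theta_t$ for all $t$. The form $\chi=(\exp Y)^*a_n^*\psi-\bar\psi$ is exact and is $O(\epsilon')$ in $C(I_n;H^s)\cap L^2(I_n;H^{s+1})$. Equation \eqref{eq:gauged} then bounds $\partial_t\chi$. The last claim follows by differentiating $\Theta_t\circ\Theta_t^{-1}=\mathrm{id}$.
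\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}: uniqueness]
Let $\cU$ be the $C^{s+3}$-ball of radius $\epsilon'$ about $\bar\psi$, with $\epsilon'$ small compared to $\epsilon$. Let $(f,\psi(t))$ be any pair as in (i), and let $\chi$ be given by Lemma \ref{lem:gauge}. Then the corresponding $(x,w)$ lies in $\mathcal S$ and has $|x|\le\epsilon$. It satisfies \eqref{eq:data}, since $\chi(0)=\psi_0-\bar\psi+Af$. So it is the solution found in Lemma \ref{lem:fixed}. This determines $\chi$, and hence $f$, $\Theta_t$ and $\psi(t)$.
\end{proof}

\section{Derivative estimates}\label{sec:shi}

\subsection{Evolution equations}
We write $\circledast$ for contractions using $g$, $\varphi$ and $\psi$. The full torsion tensor of a co-closed $G_2$-structure is symmetric and satisfies \cite[\S\S2,4]{Gri20}
\begin{gather*}
\nabla\varphi=\bT\circledast\psi,\qquad \nabla\psi=\bT\circledast\varphi,\qquad \tr\bT=\tfrac74\tau_0,\qquad \Div\bT=d\tr\bT,\\
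\nabla_i\bT_{jk}-\nabla_j\bT_{ik}=\Rm\circledast\varphi+\bT\circledast\bT .
\end{gather*}
Along \eqref{eq:LCF} we have $\partial_tg=-2\Ric+\bT\circledast\bT$ \cite[\S4]{Gri20}, and $\pi_{27}\partial_t\psi$ is a linear function of $\partial_tg$. Combining these facts with \eqref{eq:backward} and the usual variation formula for curvature, we obtain a forward, a backward and an elliptic equation:
\begin{align}
(\partial_t+\nabla^*\nabla)\Rm&=\nabla^2(\bT\circledast\bT)+\Rm\circledast\Rm+\Rm\circledast\bT\circledast\bT,\label{eq:Rm}\\
(\partial_t-\nabla^*\nabla)\tau_0&=\Rm\circledast\bT+\bT\circledast\bT\circledast\bT,\label{eq:tau}\\
\nabla^*\nabla\bT&=-\tfrac74\nabla^2\tau_0+\nabla(\Rm\circledast\varphi+\bT\circledast\bT)+\Rm\circledast\bT.\label{eq:T}
\end{align}
Here the terms $\nabla^2(\cdots)$ and $\nabla(\cdots)$ may include contractions with $g$.

\subsection{Proof of Theorem \ref{thm:shi}}
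We use a standard point-picking argument. We may assume $K>0$. Fix $k\ge4$ and set
\[
\Lambda(t)=\max_M\sum_{j=0}^k\big(|\nabla^j\Rm|+|\nabla^{j+1}\bT|\big)^{2/(j+2)},\qquad \ell(t)=\min\{K^{-1},t,T-t\}.
\]
It suffices to bound $\ell\Lambda$ by a constant depending only on $k$. If this fails, there is a sequence of solutions for which $\max\ell\Lambda\to\infty$. Let $t_i$ be a time at which the maximum is attained. Since $\ell$ is $1$-Lipschitz, $\Lambda(t)\le2\Lambda(t_i)$ for $|t-t_i|\le\ell(t_i)/2$. After translating and rescaling parabolically, we obtain solutions on $[-1,1]$ with
\[
\Lambda\le2,\qquad \Lambda(0)=1,\qquad \sup(|\Rm|+|\bT|^2)\to0 .
\]
Let $z_i$ be a point realizing $\Lambda(0)$. Pull each solution back by the exponential map of $g(0)$ at $z_i$ to a Euclidean ball of fixed radius. There the metrics $g(t)$ are uniformly positive definite and uniformly bounded in $C^2$.

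Put $U=\nabla^k\Rm$ and $Z=\nabla^{k+1}\tau_0$. Differentiate \eqref{eq:Rm} and \eqref{eq:tau}, and commute derivatives. Since $\Lambda\le2$, both $(\partial_t+\nabla^*\nabla)U$ and $(\partial_t-\nabla^*\nabla)Z$ have the form $\nabla F+F'$, with $F$ and $F'$ uniformly bounded. In coordinates, a connection term $\Gamma\,\partial U$ equals $\partial(\Gamma U)-(\partial\Gamma)U$, so it also has this form. Thus each component of $U$ satisfies a scalar forward parabolic equation in divergence form with bounded data, and each component of $Z$ satisfies a backward one. Because $t=0$ is an interior time, the De Giorgi--Nash estimates give uniform $C^\gamma$ bounds for both $U(0)$ and $Z(0)$ on a smaller ball, for some $\gamma>0$.

Next apply $\nabla^k$ to \eqref{eq:T} at $t=0$. This gives $\nabla^*\nabla(\nabla^k\bT)=\nabla F+F'$, where $F'$ is bounded and $F$ is linear in $(U,Z)$ with Lipschitz coefficients. Schauder estimates for divergence-form equations then bound $\nabla^k\bT$ in $C^{1,\gamma}$ on a smaller ball.

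Hence the tensors $\nabla^j\Rm$ and $\nabla^{j+1}\bT$, for $j\le k$, are equicontinuous near $z_i$ at $t=0$. If a sequence of tensors tends to zero locally uniformly and has equicontinuous covariant derivatives, then these derivatives also tend to zero, as one sees by integrating along geodesics. Starting from $\Rm\to0$ and $\bT\to0$, we conclude inductively that all the terms in $\Lambda(0)$ tend to zero at $z_i$. This contradicts $\Lambda(0)=1$.\qed

\section{3-Sasakian case}\label{sec:3Sak}

We finish by checking \eqref{eq:nonres} in the cases listed in Theorem \ref{thm:3Sak}. Rescale so that $\kappa^2=16$ and $\Ric=6g$. We must show that $8$ is not an eigenvalue of the Laplacian on functions.

\begin{proof}[Proof of Theorem \ref{thm:3Sak}]
Suppose first that $g$ is Sasaki--Einstein, with Reeb field $\xi$, and that $\Delta u=8u$ with $u\neq0$. Then $r^\nu u$ is harmonic on the Ricci-flat K\"ahler cone over $M$, where $\nu(\nu+6)=8$, that is, $\nu=\sqrt{17}-3\in(1,2)$. A homogeneous harmonic function of degree in $[1,2)$ on such a cone is pluriharmonic \cite[Theorem 2.14]{HS}. Restricting to the complex curves spanned by $r\partial_r$ and $\xi$ gives $\xi\xi u=-\nu^2u$. If the structure is quasi-regular, then $\xi$ generates a circle action whose period is a rational multiple of $2\pi$, because the holomorphic volume form has weight $4$ under $\xi$. This forces $\nu$ to be rational, a contradiction. This case includes all 3-Sasakian metrics.

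Now write a 3-Sasakian metric as $g_V+g_H$, with respect to the fibration by $SU(2)$-orbits over a $4$-orbifold with $\Ric=12g_H$. The squashed n$G_2$ metric with $\kappa=4$ is $\frac9{25}g_V+\frac95g_H$, see \cite[\S5.2]{LS}. Its Laplacian is $\frac{25}9\Delta_V+\frac59\Delta_H$. The vertical and horizontal Laplacians $\Delta_V$ and $\Delta_H$ are non-negative and commute, and $\Delta_V$ has eigenvalues among $m(m+2)$ for integers $m\ge0$. A joint eigenfunction with $m\ge1$ has eigenvalue at least $\frac{25}3>8$. A non-constant one with $m=0$ descends to the orbifold, where Lichnerowicz's estimate gives $\Delta_H\ge16$. Its eigenvalue is therefore at least $\frac{80}9>8$.
\end{proof}

\begin{remark}
The squashed n$G_2$-structure on the Aloff--Wallach space $N_{1,1}$ has infinitesimal deformations \cite{AS}, and they are obstructed \cite{NS}. So the non-integrable case of Theorem \ref{thm:stab} already occurs among the homogeneous examples covered by Theorem \ref{thm:3Sak}.
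\end{remark}

\end{document}
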